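\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}

\title{A point source criterion for dilation invariant inequalities with $L^1$ data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begingroup
\narrower\noindent
{\it Abstract.} We determine which dilation invariant integral functionals with $C^{1,\alpha}$ integrands can be estimated in terms of $\|Au\|_{L^1}$, where $A$ is an arbitrary homogeneous elliptic system with constant coefficients. The integrand need not be homogeneous, and it may involve derivatives of several orders, including the order of $A$. The answer depends only on its spherical means on fundamental solutions. The sections are: 1. Point source formula for potentials and singular integrals, 2. Criterion for elliptic systems, 3. Inequalities of Hardy type, 4. Estimates involving derivatives of the highest order, 5. Two inequalities with sharp leading constants, 6. Curvature integrals of conformally flat metrics.
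\par
\endgroup

\section*{Introduction}

Suppose that a dilation invariant integral functional of $u$ is to be estimated by the $L^1$ norm of $Au$, where $A$ is elliptic. This paper deals with the question whether a point source is the only possible obstruction.

The model case is due to Maz'ya and Shaposhnikova \cite{MS}. They showed that
\begin{equation}\label{ms}
\Bigl|\int_{\R^2}\sum_{i,j=1}^2 a_{ij}\,u_{x_i}u_{x_j}\,dx\Bigr|\le C\Bigl(\int_{\R^2}|\Delta u|\,dx\Bigr)^2,\qquad u\in C_0^\infty(\R^2),
\end{equation}
holds exactly when $a_{11}+a_{22}=0$, that is, when the integrand has zero mean on circles for $u=\log|x|$. Maz'ya \cite{M} conjectured the same criterion for $\int\Phi(\nabla u)\,dx$ in $\R^n$, with $\Phi$ locally Lipschitz and positively homogeneous of degree $n/(n-1)$. The conjecture was proved by Stolyarov \cite{S1}. His theorem has been extended to domains \cite{S3} and to vector-valued data (\cite{D}, Theorem 4.1); for further developments see \cite{LZ1}, \cite{LZ2}.

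Another line of research starts with the estimates of Bourgain and Brezis \cite{BB} and of Lanzani and Stein \cite{LS} for overdetermined systems. Van Schaftingen \cite{VS} proved that an elliptic operator satisfies the limiting Sobolev inequality if and only if it is {\it canceling}, which means that it admits no point sources. The corresponding Hardy inequality is due to Bousquet and Van Schaftingen \cite{BV}.

The integrands in these theorems are positively homogeneous and contain derivatives of a single order, less than that of the operator. To our knowledge, no criterion has been available for several orders or for the highest one. In the latter case there is a different obstruction: by Ornstein's theorem \cite{O}, \cite{KK}, the highest derivatives admit no nontrivial estimates in $L^1$. We shall see that this obstruction disappears as soon as the integrand is of class $C^{1,\alpha}$.

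\smallskip

We need some notation. Throughout, $n\ge2$, the norm in $L^p(\R^n)$ is written $\|\cdot\|_p$, and $\nabla_j$ is the gradient of order $j$. Let $A=\sum_{|\beta|=k}A_\beta\partial^\beta$, $k\ge1$, where the $A_\beta$ are linear maps between real Euclidean spaces $V$ and $E$. We assume that $A$ is elliptic, i.e. $A(\xi)=\sum A_\beta\xi^\beta$ is injective for $\xi\ne0$. The possible intensities of point sources form the subspace
$$E_0=\bigcap_{\xi\ne0}A(\xi)V,$$
and $A$ is canceling if $E_0=\{0\}$. We consider all derivatives which decay at infinity in the case of a point source:
$$Ju=(\nabla_ju)_{j_0\le j\le k},\qquad j_0=\max\{0,\,k-n+1\}.$$
The dilation $u(x)\to t^{n-k}u(tx)$ preserves $\|Au\|_1$. It acts on the values $z=(z_j)$ of $Ju$ by $t\circ z=(t^{n-k+j}z_j)$. Accordingly, $\Phi$ is called dilation invariant if
\begin{equation}\label{inv}
\Phi(t\circ z)=t^n\Phi(z),\qquad t>0.
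\end{equation}
Let $G$ be the fundamental matrix of $A$, let $K=JG$, and put
\begin{equation}\label{I}
I(e)=\int_{S^{n-1}}\Phi\bigl(K(\omega)e\bigr)\,ds_\omega .
\end{equation}
Our main result, Theorem \ref{main}, states that for every dilation invariant $\Phi\in C^{1,\alpha}_{\rm loc}$ and every $\Lambda>0$
\begin{equation}\label{sup}
\sup\Bigl\{\int_{\R^n}\Phi(Ju)\,dx:\ u\in C_0^\infty(\R^n,V),\ \|Au\|_1\le\Lambda\Bigr\}<\infty
\end{equation}
if and only if
\begin{equation}\label{test}
I(e)\le0\quad\mbox{for all } e\in E_0 \mbox{ with } |e|<\Lambda/2.
\end{equation}
In fact, regularity of $\Phi$ is needed only at the points $K(\omega)e$, and a Lipschitz condition suffices in the lower order variables. Thus the theorem contains both Maz'ya's conjecture and Van Schaftingen's theorem. Neither is used in the proof.

\smallskip

The criterion rests on a formula, proved in Section 1, which expresses the functional through $I$ up to a bounded error. The idea of measuring the distance from a point mass at each scale, and of summing these distances by means of a power of the mass, comes from \cite{S1}. The splitting of the data into three zones follows \cite{M}. The new element is a partition of unity made of the Riesz kernel divided by the Riesz potential of $|Au|$. For a suitable order of this kernel, it reduces the whole problem to one estimate on a spherical shell, valid for all orders of derivatives at once.

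In Section 2 we deduce the criterion. In Section 3 we let $\Phi$ depend on $x$, which brings in inequalities of Hardy type such as those of \cite{M} and \cite{BV}.

\smallskip

Section 4 concerns the highest derivatives. Korn's inequality fails in $L^1$, but we prove that
\begin{equation}\label{korn}
\int_{\R^n}|\nabla u|^\theta\,|u|^{\frac{(1-\theta)n}{n-1}}\,dx\le C\,\|\nabla u+(\nabla u)^T\|_1^{\frac{n-\theta}{n-1}}
\end{equation}
for every $\theta\in(0,1)$. Inequalities of this kind characterize canceling operators. We also show that the criterion is false under a mere Lipschitz condition in the highest derivatives.

\smallskip

Since the criterion includes the case of equality in (\ref{test}), it yields sharp constants. These are treated in Section 5. For instance, in $\R^4$
\begin{equation}\label{four}
\|\nabla u\|_4^4\le\frac{1}{(32\pi^2)^2}\,\|\Delta^2u\|_1^2\,\|\Delta u\|_2^2+C\,\|\Delta^2u\|_1^4,
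\end{equation}
and the first constant cannot be decreased, whatever $C$ may be. We do not find the best value of $C$ here, nor the value of the supremum in (\ref{sup}).

In Section 6 we describe the scale invariant curvature integrals of a conformally flat metric which are controlled by its total absolute $Q$-curvature.

\section{Point source formula for potentials and singular integrals}

No differential operator appears in this section. Let $0<a=a_1\le\dots\le a_l<n$. Let $K_1,\dots,K_l$ be smooth functions on $\R^n\setminus\{0\}$ whose values are linear maps from $E$ into Euclidean spaces, with $K_j$ positively homogeneous of degree $-a_j$. Let $T$ be a Fourier multiplier on $E$-valued functions, also with values in a Euclidean space, whose symbol is smooth outside the origin and positively homogeneous of degree $0$. Outside the origin the kernel of $T$ is a smooth function $K_*$, homogeneous of degree $-n$ and with zero mean on $S^{n-1}$. We put
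$$K=(K_1,\dots,K_l,K_*),\qquad \cK f=(K_1*f,\dots,K_l*f,\,Tf).$$
The values of $\cK f$ are denoted by $z=(z',z_*)$, $z'=(z_1,\dots,z_l)$, and
$$t\circ z=(t^{a_1}z_1,\dots,t^{a_l}z_l,\,t^nz_*).$$

Let $\cE$ be a subset of $E$ containing $0$. A real Borel function $\Phi$ subject to (\ref{inv}) is called {\it admissible on} $\cE$ if there are $\alpha\in(0,1)$ and a function $\ell(\omega,e)$ with the following property. For every $R$ there is $C$ such that
\begin{equation}\label{H1}
\bigl|\Phi(K(\omega)e+w)-\Phi(K(\omega)e)-\ell(\omega,e)\cdot w_*\bigr|\le C\bigl(|e|^\alpha|w'|+|w|^{1+\alpha}\bigr),
\end{equation}
\begin{equation}\label{H2}
\|\ell(\cdot,e)\|_{C^\alpha(S^{n-1})}\le C|e|^\alpha
\end{equation}
whenever $\omega\in S^{n-1}$, $e\in\cE$, $|e|\le R$ and $|w|\le R$. These conditions persist when $\alpha$ is decreased. By (\ref{inv}), $\Phi(0)=0$, so the case $e=0$ reads
\begin{equation}\label{H0}
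|\Phi(w)|\le C|w|^{1+\alpha},\qquad |w|\le R.
\end{equation}

\noindent
{\bf Remark 1} The following dilation invariant functions are admissible.

$(i)$ Functions in $C^{1,\alpha}_{\rm loc}$ with zero differential at the origin. Here $\ell(\omega,e)=\nabla_{z_*}\Phi(K(\omega)e)$.

$(ii)$ Locally Lipschitz functions of $z'$ which are positively homogeneous of degree $p>1$. Here $\ell=0$ and $\alpha\le p-1$.

$(iii)$ For $\cE=\{0\}$, all Borel functions satisfying (\ref{H0}).

\medskip

We consider nonzero $E$-valued measures $f=g\,dx+v\,\delta_{x_0}$, where $g\in L^1\cap L^2$ and the vector $v$ is annihilated by the symbol of $T$, so that $Tf=Tg$. (The atom is needed only in Section 3.) Let $\mu=|f|$ and $\|f\|=\mu(\R^n)$. We fix the numbers
$$\varkappa=\frac{n-a_l}{2n},\qquad \gamma=\varkappa a,\qquad b=n-\varkappa(n-a),$$
so that $0<\gamma<a\le a_l<b<n$, and we put
$$\psi_{y,r}(x)=\Bigl(1+\frac{|x-y|}{r}\Bigr)^{-\gamma},\qquad M(y,r)=\int\psi_{y,r}\,d\mu,$$
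\begin{equation}\label{D}
D(y,r)=r\,\frac{\partial M}{\partial r}=\gamma\int\frac{|x-y|}{r}\Bigl(1+\frac{|x-y|}{r}\Bigr)^{-\gamma-1}d\mu(x).
\end{equation}
Thus $M$ is the mass seen from $y$ at the scale $r$. We have $D\le\gamma M$, and $D/M$ is small when this mass is concentrated near $y$.

\begin{theorem}\label{formula}
Let $\Phi$ be admissible on $\cE$ and let $I$ be given by $(\ref{I})$. Let $\|f\|\le\Lambda$ and $\Phi(\cK f)\in L^1$. Suppose that $e(y,r)$ is a Borel function with values in $\cE$ such that
\begin{equation}\label{e}
\Bigl|e(y,r)-\int\psi_{y,r}\,df\Bigr|\le C_0\,D(y,r).
\end{equation}
Then
\begin{equation}\label{form}
\Bigl|\int_{\R^n}\Phi(\cK f)\,dx-\int_{\R^n}\int_0^\infty\frac{I(e(y,r))}{M(y,r)}\,\frac{dr}{r}\,d\mu(y)\Bigr|\le C,
\end{equation}
where the double integral converges absolutely and $C$ depends only on $\cK$, $\Phi$, $\cE$, $\Lambda$ and $C_0$.
\end{theorem}

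We first collect the required properties of $T$.

\begin{lemma}\label{cz}
Let $g\in L^1\cap L^2$ and $\alpha,\sigma\in(0,1)$. Let $X$ be a measurable set and let $\varphi\in C^\alpha$ vanish for $|x|\ge2$. Then
\begin{equation}\label{cz1}
|\{|Tg|>1\}|+\int_{|Tg|\le1}|Tg|^{1+\alpha}dx\le C\|g\|_1,
\end{equation}
\begin{equation}\label{cz2}
\int_X|Tg|^\sigma dx\le C|X|^{1-\sigma}\|g\|_1^\sigma,
\end{equation}
\begin{equation}\label{cz3}
\Bigl|\int_{|Tg|\le1}\varphi\cdot Tg\,dx\Bigr|\le C\|\varphi\|_{C^\alpha}\|g\|_1.
\end{equation}
\end{lemma}

\noindent
{\bf Proof.} The first two estimates follow by integrating the weak type inequality $|\{|Tg|>t\}|\le C\|g\|_1/t$. To prove (\ref{cz3}), we use the Calder\'on--Zygmund decomposition at height $1$ (\cite{St}, Ch. II). It gives $g=g_1+g_2$ and a set $\Omega$ such that
$$\|g_1\|_1+\|Tg_1\|_2^2+|\Omega|+\int_{\R^n\setminus\Omega}|Tg_2|\,dx\le C\|g\|_1.$$
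The set $Y=\Omega\cup\{|Tg|>1\}$ has measure at most $C\|g\|_1$. Up to an error not exceeding $\|\varphi\|_\infty|\Omega|$, the integral in (\ref{cz3}) equals
$$\int_{\R^n}T^*\varphi\cdot g_1\,dx-\int_Y\varphi\cdot Tg_1\,dx+\int_{\R^n\setminus Y}\varphi\cdot Tg_2\,dx.$$
It remains to use $\|T^*\varphi\|_\infty\le C\|\varphi\|_{C^\alpha}$ in the first term and the Cauchy--Schwarz inequality in the second. $\square$

\medskip

\noindent
{\bf Proof of Theorem \ref{formula}.} Decreasing $\alpha$, we may assume that
$$\theta:=1-\frac{\alpha a}{n-a}>0.$$

{\it Step 1. A pointwise majorant.} For $m$ in a bounded interval and $|z'|\le m$ we have
\begin{equation}\label{growth}
|\Phi(z)|\le Cm^{1+\alpha}\bigl(1+(|z_*|/m)^\theta\bigr).
\end{equation}
If $|z_*|\le m$, this follows from (\ref{H0}). Otherwise we define $t<1$ by $t^{n-a}|z_*|=m$. Then $|t\circ z|\le2t^am$, and (\ref{inv}) and (\ref{H0}) give $|\Phi(z)|\le Ct^{-n}(t^am)^{1+\alpha}$, which implies (\ref{growth}).

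We introduce the Riesz potentials
$$U(x)=\int\frac{d\mu(y)}{|x-y|^\gamma},\qquad W(x)=\int\frac{d\mu(y)}{|x-y|^b},$$
which are positive and almost everywhere finite. Define $m=m(x)$ and $\rho=\rho(x)$ by
$$U=m\rho^{-\gamma},\qquad W=m\rho^{-b}.$$
H\"older's inequality gives $U\le\Lambda^{1-\gamma/b}W^{\gamma/b}$, i.e. $m\le\Lambda$. Since $\gamma<a_j<b$, it also gives $|K_j*f|\le Cm\rho^{-a_j}$. Hence (\ref{growth}) applies to $\rho\circ\cK f$, and
$$\frac{|\Phi(\cK f)|}{W}\le Cm^\alpha\rho^{b-n}\Bigl(1+\Bigl(\rho^{n-b}\frac{|Tf|}{W}\Bigr)^\theta\Bigr).$$
By the choice of exponents, $\gamma\alpha=(n-b)(1-\theta)$, so that $m^\alpha\rho^{b-n}=U^\alpha\rho^{-\theta(n-b)}$. Moreover, $n-b\le b-\gamma$, so that $\rho^{b-n}\le1+W/U$. Therefore,
\begin{equation}\label{major}
\frac{|\Phi(\cK f)|}{W}\le C\,U^\alpha\Bigl(1+\frac WU+\frac{|Tf|}{W}\Bigr)^\theta.
\end{equation}

{\it Step 2. Reduction to a shell.} Let $\chi\in C_0^\infty(1/2,2)$, $\chi\ge0$, $\int\chi(t)\,dt/t=1$. For almost all $x$,
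$$\int_{\R^n}\int_0^\infty\chi\Bigl(\frac{|x-y|}{r}\Bigr)\frac{|x-y|^{-b}}{W(x)}\,\frac{dr}{r}\,d\mu(y)=1.$$
By Fubini's theorem, $\int\Phi(\cK f)\,dx=\iint F(y,r)\,r^{-1}dr\,d\mu(y)$, where
$$F(y,r)=\int_{\R^n}\chi\Bigl(\frac{|x-y|}{r}\Bigr)\,\Phi(\cK f(x))\,\frac{|x-y|^{-b}}{W(x)}\,dx.$$
We shall prove that for all $y$ and $r$
\begin{equation}\label{key}
\Bigl|F-\frac{I(e)}{M}\Bigr|\le CM^{\alpha-1}D.
\end{equation}
This implies the theorem, because by (\ref{D})
$$\int_0^\infty M^{\alpha-1}D\,\frac{dr}{r}=\int_0^\infty M^{\alpha-1}\frac{\partial M}{\partial r}\,dr\le\frac{\Lambda^\alpha}{\alpha}.$$
Replacing $f$ by its image under $x\to(x-y)/r$ and using (\ref{inv}), we may assume that $y=0$ and $r=1$. From now on $M$, $D$, $F$ are numbers and $e$ is a fixed vector with $|e|\le CM$. Let $S=\{1/2<|x|<2\}$. We write $f=f_0+f_1+f_2$, where the summands are the restrictions of $f$ to $\{|x|<1/4\}$, $\{1/4\le|x|\le4\}$ and $\{|x|>4\}$.

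\smallskip

{\it Step 3. The mass is not concentrated.} Put $q=n/a$ and $\sigma=\theta/(1-\alpha/q)$. Then $\gamma q<n$ and $0<\sigma<1$. Since $U\ge cM$ on $S$, it follows from (\ref{major}) and Young's inequality that
\begin{equation}\label{shell}
\frac{|\Phi(\cK f)|}{W}\le CM^\alpha\Bigl(1+\Bigl(\frac UM\Bigr)^q+\frac WM+\Bigl(\frac{|Tf|}{W}\Bigr)^\sigma\Bigr)\quad\mbox{on } S.
\end{equation}
By Minkowski's inequality, $\|U\|_{L^q(S)}+\|W\|_{L^1(S)}\le CM$. Next, let $M'=\int(1+|x|)^{-b}d\mu$. On $S$ we have $W\ge cM'$ and $|Tf_2|\le CM'$. Also, $\|f_0+f_1\|\le CM'$. By (\ref{cz2}), the last term in (\ref{shell}) has a bounded integral over $S$ as well. Thus $|F|\le CM^\alpha$. Besides, $|I(e)|\le CM^{1+\alpha}$ by (\ref{H0}). This proves (\ref{key}) in the case $D\ge\varepsilon_0M$, for any fixed $\varepsilon_0>0$.

\smallskip

{\it Step 4. The mass is concentrated.} Let $\varepsilon:=D/M<\varepsilon_0$. By (\ref{D}),
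\begin{equation}\label{zones}
\int_{|x|<1/4}|x|\,d\mu+\|f_1\|+\int_{|x|>4}|x|^{-\gamma}d\mu\le CD.
\end{equation}
Together with (\ref{e}), this gives $\|f_0\|=M+O(D)$ and $\int df_0=e+O(D)$. We fix $\varepsilon_0<1$ so small that $\|f_0\|\ge M/2$. Then $W\ge cM$ on $S$.

All our kernels are smooth outside the origin and decay at least as $|x|^{-\gamma}$. Hence (\ref{zones}) shows that
$$\cK(f_0+f_2)(x)=K(x)e+O(D),\qquad x\in S.$$
For the same reason, the contributions of $|f_0|+|f_2|$ to $U$ and $W$ are $M|x|^{-\gamma}+O(D)$ and $M|x|^{-b}+O(D)$ on $S$. We put
$$z=K(x)e,\qquad w=\cK f-z,\qquad \tau=M^{-1}Tf_1,$$
$$h=\frac{|w'|+|w_*-M\tau|}{M}+\Bigl|\frac WM-|x|^{-b}\Bigr|+\Bigl|\frac UM-|x|^{-\gamma}\Bigr|^q.$$
The functions $K_j$, $|x|^{-b}$ and $|x|^{-\gamma q}$ are locally integrable, and $\|f_1\|\le C\varepsilon M$. Therefore,
\begin{equation}\label{h}
\int_Sh\,dx\le C\varepsilon.
\end{equation}
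Let $X$ be the subset of $S$ where $h>1$ or $|\tau|>1$. By (\ref{h}) and (\ref{cz1}), $|X|\le C\varepsilon$. From (\ref{shell}), (\ref{H0}) and (\ref{cz2}) we obtain
\begin{equation}\label{bad}
\int_X\Bigl(\frac{|\Phi(\cK f)|}{W}+\frac{|\Phi(z)|}{M}\Bigr)dx\le CM^\alpha\int_X(1+h+|\tau|^\sigma)\,dx\le CM^\alpha\varepsilon.
\end{equation}

On $S\setminus X$ we have $|w|\le2M$. Applying (\ref{H1}) to $|x|\circ(z+w)$, with $\omega=x/|x|$, and using (\ref{inv}) and (\ref{H2}), we find
$$\Phi(\cK f)=\Phi(z)+M\,\ell(\omega,e)\cdot\tau+O\bigl(M^{1+\alpha}(h+|\tau|^{1+\alpha})\bigr).$$
Each term on the right is $O(M^{1+\alpha})$, and $|x|^{-b}/W=(1+O(h))/M$. Consequently,
$$\Phi(\cK f)\,\frac{|x|^{-b}}{W}-\frac{\Phi(z)}{M}=\ell(\omega,e)\cdot\tau+O\bigl(M^\alpha(h+|\tau|^{1+\alpha})\bigr)\quad\mbox{on } S\setminus X.$$
We multiply this by $\chi(|x|)$ and integrate over $S\setminus X$. The remainder contributes $O(M^\alpha\varepsilon)$ by (\ref{h}) and (\ref{cz1}). In the term $\chi\,\ell\cdot\tau$ we may extend the integration to $\{|\tau|\le1\}$ with an error $O(M^\alpha|X|)$. The resulting integral is $O(M^\alpha\varepsilon)$ by (\ref{cz3}) and (\ref{H2}). Taking (\ref{bad}) into account, we arrive at
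$$\Bigl|F-\frac1M\int_S\chi(|x|)\,\Phi(K(x)e)\,dx\Bigr|\le CM^\alpha\varepsilon.$$
By (\ref{inv}), the last integral equals $I(e)$, and (\ref{key}) follows. $\square$

\medskip

\noindent
{\bf Remark 2} If $\cE=E$, one can take $e(y,r)=\int\psi_{y,r}\,df$. For $l=1$, $T=0$, $I=0$ and $\Phi$ as in Remark 1 $(ii)$, Theorem \ref{formula} then becomes the theorem of \cite{S1} for smooth kernels, with vector-valued data allowed as in \cite{D}.

\section{Criterion for elliptic systems}

We return to the notation of the Introduction. The fundamental matrix $G$ is the inverse Fourier transform of a regularization of
$$i^{-k}\bigl(A(\xi)^*A(\xi)\bigr)^{-1}A(\xi)^*.$$
By \cite{BV}, Lemma 2.1 and its proof, $G$ is locally integrable and smooth outside the origin, $u=G*Au$ for $u\in C_0^\infty$, and $\nabla_jG$ is a homogeneous distribution of degree $k-n-j$ for $j>k-n$. The Fourier transform of $AG$ is the orthogonal projection onto $A(\xi)V$, so that
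\begin{equation}\label{AG}
A(Ge)=e\,\delta_0\qquad\mbox{for } e\in E_0.
\end{equation}
Thus $Ju=\cK(Au)$ in the sense of Section 1. The kernels are $\nabla_jG$, $j_0\le j<k$, with exponents $n-k+j\ge1$, and $T$ is the convolution with $\nabla_kG$.

\begin{theorem}\label{main}
Let $\Lambda>0$ and let $\Phi$ be dilation invariant. Suppose that $\Phi\in C^{1,\alpha}_{\rm loc}$ for some $\alpha>0$, or that $\Phi$ is admissible on $E_0$. Then $(\ref{sup})$ holds if and only if $(\ref{test})$ does.
\end{theorem}

The proof requires two lemmas. The first is a variant of the integration by parts in \cite{BV}, Lemma 2.2, which goes back to \cite{VS}. By $\Pi$ we denote the orthogonal projection of $E$ onto $E_0$.

\begin{lemma}\label{proj}
Let $u\in C_0^\infty$ and $f=Au$. Then $e(y,r)=\Pi\int\psi_{y,r}f\,dx$ satisfies $(\ref{e})$, with $C_0$ depending only on $A$ and $\gamma$.
\end{lemma}

\noindent
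{\bf Proof.} We may take $y=0$, $r=1$. The matrix
$$L(\xi)=\det\bigl(A(\xi)^*A(\xi)\bigr)\Bigl({\rm Id}-A(\xi)\bigl(A(\xi)^*A(\xi)\bigr)^{-1}A(\xi)^*\Bigr)$$
is a homogeneous polynomial $\sum L_\beta\xi^\beta$, and its kernel is $A(\xi)V$ for $\xi\ne0$. Hence $\sum L_\beta\partial^\beta f=0$ and $\bigcap\ker L_\beta=E_0$. The second relation provides linear maps $N_\beta$ with $\sum N_\beta L_\beta={\rm Id}-\Pi$. Let $\zeta\in C_0^\infty$ be equal to $1$ near the origin, and let
$$\Theta(x)=\sum_{\beta,\beta'}\partial^{\beta'}\bigl(\zeta(x)\,x^\beta/\beta!\bigr)\,N_\beta L_{\beta'}.$$
Integration by parts gives $\int\Theta f\,dx=0$. The matrix $\Theta$ has compact support and equals ${\rm Id}-\Pi$ near the origin. Therefore,
$$\bigl|\psi_{0,1}(x)({\rm Id}-\Pi)-\Theta(x)\bigr|\le C|x|(1+|x|)^{-\gamma-1},$$
and the assertion follows from (\ref{D}). $\square$

\begin{lemma}\label{testf}
Let $e\in E_0$ and $\kappa>0$. There are functions $u_{\varepsilon,\eta}\in C_0^\infty$, $0<\varepsilon,\eta\le1$, with supports in a fixed ball, such that
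$$2|e|\le\|Au_{\varepsilon,\eta}\|_1\le2|e|+\kappa,\qquad \|Au_{\varepsilon,\eta}\|_\infty=O(\varepsilon^{-n}+\eta^{-n}),$$
and, for every $\Phi$ admissible on $E_0$,
\begin{equation}\label{log}
\int_{\R^n}\Phi(Ju_{\varepsilon,\eta})\,dx=I(e)\log\frac1\varepsilon+I(-e)\log\frac1\eta+O(1).
\end{equation}
\end{lemma}

\noindent
{\bf Proof.} Let $\varphi_\varepsilon(x)=\varepsilon^{-n}\varphi(x/\varepsilon)$ be a nonnegative mollifier supported in $\{|x|\le\varepsilon/4\}$, and let $|x_1|=2$. We put
$$v=(Ge)*\bigl(\varphi_\varepsilon-\varphi_\eta(\cdot-x_1)\bigr).$$
By (\ref{AG}), $Av=(\varphi_\varepsilon-\varphi_\eta(\cdot-x_1))\,e$. For $|x|\ge4$ and $j_0\le j\le k$ we have $|\nabla_jv|\le C|x|^{k-n-j-1}$. Let $R\ge4$ and let $P$ be the Taylor polynomial of $v$ of degree $j_0-1$ at a point of the sphere $|x|=R$ (with $P=0$ if $j_0=0$). Then
$$|\nabla_j(v-P)|\le CR^{k-n-j-1}\qquad\mbox{for } R\le|x|\le2R,\ \ 0\le j\le k.$$
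We set $u_{\varepsilon,\eta}=\zeta(x/R)(v-P)$, where $\zeta$ is smooth, $\zeta=1$ for $|x|\le1$ and $\zeta=0$ for $|x|\ge2$. The cut-off adds $O(1/R)$ to $\|Av\|_1$, and we fix $R$ so that this is less than $\kappa$.

For $|x|\le\varepsilon$ we have $\varepsilon\circ Ju_{\varepsilon,\eta}=O(1)$, while
\begin{equation}\label{near}
|x|\circ Ju_{\varepsilon,\eta}(x)=K(x/|x|)\,e+O\bigl(\varepsilon/|x|+|x|\bigr)\qquad\mbox{for }\varepsilon\le|x|\le1.
\end{equation}
By (\ref{inv}), (\ref{H1}) and (\ref{H2}), the ball $|x|\le1$ contributes $I(e)\log(1/\varepsilon)+O(1)$ to the integral. In the same way, the ball $|x-x_1|\le1$ gives the second term in (\ref{log}). Outside these balls $Ju_{\varepsilon,\eta}$ is uniformly bounded. $\square$

\medskip

\noindent
{\bf Proof of Theorem \ref{main}.} If $\Phi\in C^{1,\alpha}_{\rm loc}$, then by (\ref{inv}) its differential at the origin is a linear function of $z_k$ alone. Subtracting it from $\Phi$ changes neither the functional nor $I$, because $\int\nabla_ku\,dx=0$ and $K_*$ has zero spherical mean. In view of Remark 1 $(i)$, it suffices to treat admissible $\Phi$.

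The necessity of (\ref{test}) follows from (\ref{log}) with $\eta=1$ and $\varepsilon\to0$.

Conversely, let (\ref{test}) hold, let $f=Au\ne0$ and $\|f\|_1\le\Lambda$. We take $e(y,r)$ from Lemma \ref{proj}. Since $\int f\,dx=0$ and $0<\psi_{y,r}<1$ almost everywhere,
\begin{equation}\label{half}
|e(y,r)|\le\int\Bigl|\psi_{y,r}-\frac12\Bigr|\,|f|\,dx<\frac{\Lambda}{2}.
\end{equation}
Hence the double integral in (\ref{form}) is nonpositive, and (\ref{sup}) follows. $\square$

\medskip

For homogeneous integrands the theorem takes the following form.

\begin{corollary}\label{hom}
Let $\Phi$ be admissible on $E_0$ and positively homogeneous of degree $p>1$. The inequality
$$\int_{\R^n}\Phi(Ju)\,dx\le C\,\|Au\|_1^p,\qquad u\in C_0^\infty(\R^n,V),$$
holds if and only if $I\le0$ on $E_0$. It holds with the absolute value of the integral on the left if and only if $I=0$ on $E_0$.
\end{corollary}

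\noindent
{\bf Remark 3} For $A=\Delta$ and $\Phi=\Phi(z_1)$ we recover the criterion for (\ref{ms}) and Maz'ya's conjecture. For general $A$ and $j_0\le j<k$, take $\Phi=|z_j|^{n/(n-k+j)}$. If $I(e)\le0$, the locally integrable function $\nabla_jGe$ vanishes, and then $e=0$ by (\ref{AG}). This is Van Schaftingen's theorem.

\section{Inequalities of Hardy type}

Let $0<\beta<n$. A dependence of the integrand on $x$ can be expressed through the variable $\xi=x|x|^{-1-\beta}$, which is the potential of an auxiliary unit mass at the origin. We therefore apply the definitions of Section 1 to the space $E\times\R$ and the kernel
\begin{equation}\label{ext}
(e,c)\to\bigl(c\,x|x|^{-1-\beta},\ K(x)e\bigr).
\end{equation}
Dilation invariance now means that $\Phi(t^\beta\xi,t\circ z)=t^n\Phi(\xi,z)$. There are two conditions, one for sources away from the origin and one for a source at the origin.

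\begin{theorem}\label{hardy}
Let $\Phi(\xi,z)$ be admissible on $E_0\times\{0,1\}$ for the kernel $(\ref{ext})$, and let $\Phi(\xi,0)=0$. The functional
$$\int_{\R^n}\Phi\bigl(x|x|^{-1-\beta},Ju\bigr)\,dx$$
is bounded above on $\{u\in C_0^\infty:\|Au\|_1\le\Lambda\}$ if and only if
$$\int_{S^{n-1}}\Phi(0,K(\omega)e)\,ds_\omega\le0\qquad\mbox{and}\qquad\int_{S^{n-1}}\Phi(\omega,K(\omega)e)\,ds_\omega\le0$$
for all $e\in E_0$ with $|e|<\Lambda/2$.
\end{theorem}

\noindent
{\bf Proof.} Admissibility at the point $(0,1)$ gives $|\Phi(\omega,z)|\le C|z|$ for $|\omega|=1$ and bounded $z$. Hence the integrand is $O(|x|^{1-n})$ near the origin and is integrable. We apply Theorem \ref{formula} to the measure $(Au\,dx,\delta_0)$ and the pair $(e(y,r),c(y,r))$. Here $e(y,r)$ is taken from Lemma \ref{proj}, and $c(y,r)$ equals $1$ for $|y|<r$ and $0$ otherwise. With $t=|y|/r$ we have
$$|c(y,r)-\psi_{y,r}(0)|\le Ct(1+t)^{-\gamma-1}\le CD(y,r),$$
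so that (\ref{e}) holds. The sufficiency now follows from (\ref{form}) and (\ref{half}).

For the necessity we use $u_{\varepsilon,1}$ from Lemma \ref{testf}. On $\{|x|\le\varepsilon\}$ the integrand is $O(\varepsilon^{-1}|x|^{1-n})$. By (\ref{near}), the functional equals the second spherical integral times $\log(1/\varepsilon)$, plus $O(1)$. Next we take $u_{\varepsilon,1}(x-x_0)$, with $x_0$ so large that the supports stay away from the origin. Near $x_0$ the rescaled variable $\xi$ is $O(|x-x_0|^\beta)$, and we obtain the same asymptotics with the first spherical integral. $\square$

\begin{corollary}
Let $j_0\le j<k$, $q\ge1$ and $\beta=n-q(n-k+j)>0$. Let $\varphi(\omega,z_j)$ be locally Lipschitz, and positively homogeneous of degree $q$ in $z_j$. The inequality
$$\int_{\R^n}\varphi\Bigl(\frac{x}{|x|},\nabla_ju\Bigr)\frac{dx}{|x|^\beta}\le C\,\|Au\|_1^q$$
holds for all $u\in C_0^\infty$ if and only if $\int_{S^{n-1}}\varphi(\omega,\nabla_jG(\omega)e)\,ds_\omega\le0$ for all $e\in E_0$.
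\end{corollary}

\noindent
{\bf Proof.} The function $\Phi=|\xi|\,\varphi(\xi/|\xi|,z_j)$ is admissible by Remark 1 $(ii)$ and vanishes for $\xi=0$. $\square$

\medskip

The case $A=\Delta$, $\varphi=\varphi(z_1)$ with zero mean is contained in \cite{M}, Theorem 1, and the case $\varphi=|z_j|^q$ is treated in \cite{BV}.

\section{Estimates involving derivatives of the highest order}

\begin{theorem}\label{top}
Let $j_0\le j<k$, $p_j=n/(n-k+j)$ and $0<\theta<1$. The inequality
\begin{equation}\label{cano}
\int_{\R^n}|\nabla_ku|^\theta\,|\nabla_ju|^{(1-\theta)p_j}\,dx\le C\,\|Au\|_1^{\theta+(1-\theta)p_j}
\end{equation}
holds for all $u\in C_0^\infty(\R^n,V)$ if and only if $A$ is canceling.
\end{theorem}

\noindent
{\bf Proof.} The integrand is dilation invariant and homogeneous of degree greater than $1$. If $E_0=\{0\}$, then (\ref{cano}) follows from Remark 1 $(iii)$ and Corollary \ref{hom}.

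Let $0\ne e\in E_0$. By Remark 3, $\nabla_jG(\omega)e\ne0$ for some $\omega$. This function is homogeneous of negative degree, so its radial derivatives do not vanish at $\omega$. Thus $\nabla_kG(\omega)e\ne0$ and $I(e)>0$. Since the integrand is continuous and nonnegative, (\ref{near}) shows that the left-hand side of (\ref{cano}) tends to infinity for $u=u_{\varepsilon,1}$ as $\varepsilon\to0$. $\square$

\medskip

\noindent
{\bf Remark 4} The symmetric gradient is elliptic and canceling \cite{VS}, so (\ref{korn}) is a special case of (\ref{cano}). For $\theta\le(k-j)/n$, inequality (\ref{cano}) can also be derived from the weak type estimate for $\nabla_ku$ and the estimate of $\nabla_ju$ in the Lorentz space $L^{p_j,1}$ obtained in \cite{S2}. For larger $\theta$ that argument would require a second Lorentz index less than $1$. For $\theta=1$ the inequality fails by Ornstein's theorem, unless $|\nabla_ku|\le C|Au|$ pointwise.

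\medskip

We turn to the Laplacian. For a real function $u$, let $\nu=\nabla u/|\nabla u|$ and
$$\cS(u)=\frac{|({\rm Id}-\nu\otimes\nu)\,(\nabla_2u)\,\nu|}{|\nabla_2u|},$$
with $\cS(u)=0$ where $\nabla u$ or $\nabla_2u$ vanishes. The numerator is the length of the gradient of $|\nabla u|$ along the level surface of $u$, and $0\le\cS(u)\le1$.

\begin{theorem}\label{shear}
For every $s>1$,
\begin{equation}\label{sh}
\int_{\R^n}|\nabla u|^{\frac{n}{n-1}}\,\cS(u)^s\,dx\le C\,\|\Delta u\|_1^{\frac{n}{n-1}},\qquad u\in C_0^\infty(\R^n).
\end{equation}
For $n=2$ and $s=1$ this inequality is false.
\end{theorem}

\noindent
{\bf Proof.} Let $\Phi$ be the integrand and let $p=n/(n-1)$. Since $\cS$ vanishes on radial functions, $\Phi(K(\omega)e)=0$ and $I=0$. Both $|\nabla G(\omega)e|$ and $|\nabla_2G(\omega)e|$ are positive multiples of $|e|$. Hence, for a small $c>0$, $\Phi(K(\omega)e+w)$ does not exceed $C|e|^{p-s}|w|^s$ if $|w|<c|e|$, and it does not exceed $C|w|^p$ otherwise. For $s>1$ this gives (\ref{H1}) with $\ell=0$ and $1+\alpha<\min\{s,p\}$. Inequality (\ref{sh}) follows from Corollary \ref{hom}.

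Now let $n=2$ and $s=1$. We identify $\R^2$ with $\mathbb{C}$ and consider, for large $N$ and $L$,
$$v(x)=\log|x|+\frac1N\sum_{j=1}^N\log|x-L^j|.$$
We mollify $v$ with a radial kernel of very small radius, which changes $v$ only near its poles. Then we subtract $2\log R$, where $R=4L^N$, and cut the result off in the annulus $R<|x|<2R$. This gives $u\in C_0^\infty$ with $\|\Delta u\|_1$ bounded by an absolute constant.

The function $g=v_{x_1}-iv_{x_2}$ is holomorphic outside the poles, and
$$|\nabla v|=|g|,\qquad \cS(v)=2^{-1/2}\,\bigl|\sin\arg(g'/g^2)\bigr|.$$
We dilate the plane so that $L^j$ moves to $1$, and let $L\to\infty$. Locally uniformly outside $\{0,1\}$, the function $g$ tends to
$$\frac{m}{x}+\frac{1}{N(x-1)}=\frac mx\,(1+\varepsilon\zeta),\qquad m=1+\frac{j-1}{N},\quad \varepsilon=\frac{1}{mN},\quad \zeta=\frac{x}{x-1}.$$
For this limit and $|\zeta|\le N^{1/2}$,
$$-m\,g'/g^2=\frac{1+\varepsilon\zeta^2}{(1+\varepsilon\zeta)^2}=1+\varepsilon\zeta^2+O(\varepsilon|\zeta|).$$
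Consider the set where $C_1\le|\zeta|\le N^{1/2}$ and $\pi/8\le\arg\zeta\le3\pi/8$, with $C_1$ a large absolute constant. On this set $|g|^2\cS\ge c|\zeta|^2/N$, and the area elements are related by $dx=|\zeta-1|^{-4}d\zeta$. Its contribution to the integral is therefore at least $cN^{-1}\log N$. For large $L$ the $N$ sets obtained in this way are disjoint. Thus the left-hand side of (\ref{sh}) exceeds $c\log N$, and $N$ is arbitrary. $\square$

\medskip

\noindent
{\bf Remark 5} For $n=2$ and $s=1$ the integrand satisfies $I=0$ and
$$|\Phi(K(\omega)e+w)-\Phi(K(\omega)e)|\le C(|e|\,|w|+|w|^2).$$
Hence Theorem \ref{main} becomes false if $|w'|$ is replaced by $|w|$ in (\ref{H1}).

\section{Two inequalities with sharp leading constants}

In this section $E_0\ne\{0\}$. All integrands are admissible on $E_0$, and all maxima are taken over the unit sphere of $E_0$. By (\ref{H1}), the spherical means are continuous there.

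\begin{theorem}\label{sharp}
$(i)$ Let $\Phi_1$ and $\Phi_2\ge0$ be positively homogeneous of degrees $p_1\ge p_2>1$, with spherical means $I_1$ and $I_2$. Suppose that $I_2(e)>0$ for $e\ne0$ and that $\max I_1>0$. The inequality
\begin{equation}\label{mult}
\int_{\R^n}\Phi_1(Ju)\,dx\le\lambda\,\|Au\|_1^{p_1-p_2}\int_{\R^n}\Phi_2(Ju)\,dx+C\,\|Au\|_1^{p_1}
\end{equation}
holds with some $C$ for all $u\in C_0^\infty$ if and only if
$$\lambda\ge2^{p_2-p_1}\max\,(I_1/I_2).$$

$(ii)$ Let $\Phi$ be even and positively homogeneous of degree $p>1$, and let $\max I>0$. For every ball $B$ and every nonzero $u\in C_0^\infty(B)$,
\begin{equation}\label{logineq}
\int_{\R^n}\Phi(Ju)\,dx\le\|Au\|_1^p\Bigl(\frac{\max I}{2^{p-1}\,n}\,\log\frac{|B|\,\|Au\|_\infty}{\|Au\|_1}+C\Bigr).
\end{equation}
The factor in front of the logarithm cannot be decreased.
\end{theorem}

\noindent
{\bf Proof.} $(i)$ Since $\Phi_2\ge0$, it suffices to consider $\lambda\ge0$. Then, by homogeneity, (\ref{mult}) is equivalent to (\ref{sup}) with $\Lambda=1$ and $\Phi=\Phi_1-\lambda\Phi_2$. Condition (\ref{test}) states that $t^{p_1}I_1(e)\le\lambda t^{p_2}I_2(e)$ for $|e|=1$ and $0<t<1/2$. This is the required restriction on $\lambda$.

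$(ii)$ We may assume that $B$ is the unit ball and that $f=Au$ satisfies $\|f\|_1=1$. Put $N=|B|\,\|f\|_\infty\ge1$ and take $e(y,r)$ from Lemma \ref{proj}. Since $|e|\le M$, we have $I(e)/M\le|e|^{p-1}\max I$. For $y\in B$,
$$|e(y,r)|\le\min\bigl\{C(rN^{1/n})^\gamma,\ 1/2,\ C/r\bigr\}.$$
The first bound follows from $M\le r^\gamma\int|x-y|^{-\gamma}|f|\,dx$, the second from (\ref{half}), and the third from $\int f\,dx=0$. Splitting the integral at $r=N^{-1/n}$ and $r=1$, we obtain
$$\int_0^\infty|e(y,r)|^{p-1}\,\frac{dr}{r}\le\frac{\log N}{2^{p-1}\,n}+C.$$
Now (\ref{logineq}) follows from (\ref{form}).

To prove the sharpness, we take $u_{\varepsilon,\varepsilon}$ from Lemma \ref{testf}, where $2e$ is a maximum point of $I$. By (\ref{log}), the left-hand side of (\ref{logineq}) is $2^{1-p}(\max I)\log(1/\varepsilon)+O(1)$. On the right, $1\le\|Au\|_1\le1+\kappa$, and the logarithm is at most $n\log(1/\varepsilon)+O(1)$. It remains to let $\varepsilon\to0$ and then $\kappa\to0$. $\square$

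\medskip

\noindent
{\bf Remark 6} For $A=\Delta^2$ in $\R^4$ we have $G=-c\log|x|$ with $c=(8\pi^2)^{-1}$. On the unit sphere $|\nabla G|^4=c^4$ and $(\Delta G)^2=4c^2$. Part $(i)$ gives the least value $\lambda=c^2/16$, which is the constant in (\ref{four}).

\section{Curvature integrals of conformally flat metrics}

Inhomogeneous integrands with derivatives of all orders arise in conformal geometry. Let $n\ge4$ be even and let $g=e^{2u}|dx|^2$, $u\in C_0^\infty(\R^n)$. We normalize the $Q$-curvature by $Q_g\,dv_g=(-\Delta)^{n/2}u\,dx$. By $\mathcal{G}_\Lambda$ we denote the set of such metrics with $\int|Q_g|\,dv_g\le\Lambda$. Put $c_n=2^{n-1}\pi^{n/2}\Gamma(n/2)$.

\begin{corollary}
$(i)$ Let $P(g)$ be a linear combination of complete contractions of the curvature tensor and its covariant derivatives, such that $P(t^2g)=t^{-n}P(g)$ for $t>0$. The integral $\int P(g)\,dv_g$ is bounded above on $\mathcal{G}_\Lambda$ if and only if $P\le0$ for all metrics $|x|^{2c}|dx|^2$ on $\R^n\setminus\{0\}$ with $|c|<\Lambda/(2c_n)$.

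$(ii)$ Let $d_g(x)$ be the distance from the Ricci endomorphism at $x$ to the set of real multiples of orthogonal projections of rank $n-1$. For every $\Lambda>0$,
$$\sup_{\mathcal{G}_\Lambda}\int_{\R^n}d_g^{\,n/2}\,dv_g<\infty,\qquad\mbox{whereas}\qquad \sup_{\mathcal{G}_\Lambda}\int_{\R^n}|{\rm Ric}_g|^{n/2}\,dv_g=\infty.$$
\end{corollary}

\noindent
{\bf Proof.} The fundamental solution of $A=(-\Delta)^{n/2}$ is $-c_n^{-1}\log|x|$. We have $P(g)\,dv_g=\Phi(\nabla u,\dots,\nabla_nu)\,dx$, where $\Phi$ is a polynomial subject to (\ref{inv}). For $u=c\log|x|$ this function is constant on the unit sphere. Thus $(i)$ is a case of Theorem \ref{main}.

The Ricci endomorphism equals $e^{-2u}\mathcal{R}$, where
$$\mathcal{R}=-(n-2)(\nabla_2u-\nabla u\otimes\nabla u)-\bigl(\Delta u+(n-2)|\nabla u|^2\bigr)\,{\rm Id}.$$
For $u=c\log|x|$ and $x=\omega\in S^{n-1}$ this gives
$$\mathcal{R}=-(n-2)\,c\,(c+2)\,({\rm Id}-\omega\otimes\omega).$$
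The factor $e^{nu}$ cancels in both integrals in $(ii)$. The first integrand satisfies $0\le\Phi(K(\omega)e+w)\le C|w|^{n/2}$ for bounded $e$ and $w$, so it is admissible and $I=0$. The second integrand belongs to $C^{1,1}_{\rm loc}$, and $I(e)>0$ for small $e\ne0$. Both assertions follow from Theorem \ref{main}. $\square$

\end{document}
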